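# Non-abundance of strange attractors of dimension greater than 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a generic $C^1$-family of $C^r$ surface diffeomorphisms, for Lebesgue almost every parameter, a dissipative SRB measure whose homoclinic class has a quadratic tangency has dimension at most $3/2$. Above this dimension, two passages through the same fold can cancel each other's dependence on the parameter. An arbitrarily small perturbation of the family then makes the attractor leak into a sink, at almost all parameters at once.

Our aim is to find how large a non-hyperbolic attractor can be if it is to persist with positive probability in an open set of families. Let $M$ be a closed oriented surface and $2\le r<\infty$. We work in the Baire space
$$\mathfrak F=C^1\big([0,1],\mathrm{Diff}^r_+(M)\big)$$
of families $(f_a)_a$ of orientation preserving diffeomorphisms. An SRB measure is *dissipative* if the sum of its exponents is negative. It is *folded* if it is homoclinically related to a horseshoe whose stable and unstable manifolds have a quadratic tangency.

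**Theorem (Main).** *There is a residual set $\mathcal R\subset\mathfrak F$ such that for every $(f_a)_a\in\mathcal R$ and Lebesgue almost every $a$, every dissipative folded SRB measure $\mu$ of $f_a$ satisfies*
$$\dim_H\mu\le 3/2 .$$
*More precisely, every ergodic measure $\nu$ of positive entropy which is homoclinically related to $\mu$ satisfies $h(\nu)\le|\lambda^s(\nu)|/2$.*

Berger [B19] asked for abundant families of non-uniformly hyperbolic attractors with dimension approaching $3/2$. The theorem shows that this number is a true barrier. In $\mathfrak F$, no open set of families has dissipative folded SRB measures of larger dimension on a set of parameters of positive measure.

The theorem concerns families which are $C^1$ in the parameter, with any finite regularity in space. It does not exclude abundance in a $C^2$-open set of families. We also do not construct attractors below the threshold.

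## Introduction

### 0.1. History

Jakobson [J] showed that chaotic quadratic maps form a parameter set of positive measure. Benedicks and Carleson [BC] proved the same for Hénon maps of very small Jacobian, and Benedicks and Young [BY] constructed the SRB measures. This abundance was extended to open sets of families by Mora and Viana [MV], Wang and Young [WY] and Berger [B19]. All these attractors have dimension close to $1$. The value $3/2$ in Berger's problem is motivated by toy models for the parameter selection, studied by Berger and Moreira [BM].

The enemy of such attractors is the sinks found by Newhouse [N]. Tedeschini-Lalli and Yorke [TY], and Gorodetski and Kaloshin [GK], showed that sinks with few passages near a tangency are rare in a probabilistic sense. Palis and Yoccoz [PY] excluded all attractors for most parameters when the bifurcating horseshoe has dimension slightly above $1$. In the opposite direction, Berger [B16, B17] built locally generic families with infinitely many sinks at every parameter. His parablenders require a non-invertible map or a third dimension.

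For area preserving maps, elliptic islands do not destroy the surrounding chaos, and the standard map is now known to have positive entropy at large parameters [O, Sl]. In the dissipative case, one sink reached by the unstable manifolds destroys the SRB measure.

### 0.2. Current developments

We recall the facts that we use about a $C^2$ surface diffeomorphism. Let $\nu$ be an ergodic measure of positive entropy, with exponents $\lambda^s<0<\lambda^u$. Put $\delta^s=h(\nu)/|\lambda^s|$ and $\delta^u=h(\nu)/\lambda^u$.

**Dimension** [Y, LY]. We have $\delta^s,\delta^u\le1$ and $\dim_H\nu=\delta^s+\delta^u$. The measure is SRB if and only if $\delta^u=1$. In that case its support contains $W^u(x)$ for almost every $x$. (SRB measures are assumed ergodic.)

**Homoclinic relation** [BCS]. A horseshoe is a transitive, locally maximal, hyperbolic Cantor set. Two horseshoes or measures are *related* if the unstable manifolds of typical orbits of each cross transversally the stable manifolds of the other. This is an equivalence relation. The support of $\nu$ lies in the closure of the transverse homoclinic points of any periodic orbit related to $\nu$.

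**Katok's theorem** [KM, ACW, BCS]. For every $\eta>0$ there is a horseshoe related to $\nu$, with entropy greater than $h(\nu)-\eta$, all of whose invariant measures have exponents within $\eta$ of those of $\nu$.

Thus the first assertion of the Main Theorem is the case $\nu=\mu$ of the second. Some fold is needed in the hypothesis, since uniformly hyperbolic attractors persist whatever their dimension.

### 0.3. Open questions

**Question 0.1.** Is there a threshold smaller than $2$ for families which are $C^k$ in the parameter, for a given $k\ge2$? Our last perturbation is not $C^2$-small in the parameter.

**Question 0.2.** Can the horseshoe in the definition of a folded measure be replaced by a Pesin block?

### 0.4. Sketch of proof

Suppose that an orbit leaves a fold, is expanded by a factor $1/e$, and returns at a distance of order $e$ from the fold. The two passages then contribute comparable amounts to the speed at which the tangency unfolds. For one return position the contributions cancel. To reach this position, the initial point must be placed with precision $e^2$ near one of $1/e$ locations. If the unstable lamination has transverse dimension $d$, it offers $e^{-2d}$ distinct initial points at this precision. The expected number of such configurations is $e^{1-2d}$, which is large exactly when $d>1/2$.

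A tangency with almost zero speed can be made persistent over a small parameter interval, and then turned into a sink. We show that these intervals can be made to cover almost all tangency parameters.

Part I reduces the theorem to a statement about a finite system of branches. Part II proves that statement. Part III contains two analytic proofs.

Several ideas come from earlier work.

- Creating sinks from slowly unfolding tangencies is due to Berger [B16].
- Degenerate bifurcations obtained by several passages through a fold appear in [KKY] and [GTS].
- The energy estimates follow Kaufman's proof of Marstrand's theorem [K].
- Independent random translations were used by Moreira and Yoccoz [MY].
- The capture of unstable manifolds by sinks is studied in [TS, Sh].

# Part I. Folded systems

## 1. Paths and curves

We use the affine-like representation of [PY]. A *square* is the image of an orientation preserving smooth embedding of $[-\delta,\delta]^2$, with coordinates $(x,y)$. Fix $\kappa<1$. A diffeomorphism has a *branch* from a square $Q$ to a square $Q'$ if it sends $(x_0,y_0)\in Q$ to $(x_1,y_1)\in Q'$ exactly when
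$$x_0=X(y_0,x_1),\qquad y_1=Y(y_0,x_1),$$
where $X,Y$ take values in $(-\delta,\delta)$ and satisfy $|\partial_yX|+|\partial_xX|<\kappa$ and $|\partial_yY|+|\partial_xY|<\kappa$.

Consider a finite graph whose vertices are squares and whose edges are branches. The squares may overlap. A path $w$ of length $n_w$ has a representation $(X_w,Y_w)$ with the same bounds. It sends a *vertical strip* onto a *horizontal strip*. The chain rule gives
$$\partial_xX_{ww'}=\frac{\partial_xX_w\,\partial_xX_{w'}}{1-\partial_xY_w\,\partial_yX_{w'}},\tag{1}$$
and a symmetric formula for $\partial_yY_{ww'}$. Put $A_w=\max|\partial_xX_w|$ and $B_w=\max|\partial_yY_w|$.

A left-infinite path $p$ defines an unstable leaf $y=H_p(x)$. A right-infinite path $q$ defines a stable leaf $x=V_q(y)$. These leaves depend continuously, in the $C^2$-topology, on the path and on the diffeomorphism.

**Proposition 1.1.** *For a smooth compact family of diffeomorphisms, the following hold uniformly in $w$.*

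1. *Every derivative of $X_w,Y_w$ with respect to $x$, $y$ and the parameters is bounded.*
2. *Every derivative of $\log|\partial_xX_w|$ and $\log|\partial_yY_w|$ of positive order is $O(n_w)$. The first derivatives in $x$ and $y$ are $O(1)$.*
3. *$A_w,B_w\le\kappa^{n_w}$.*

The proof is in §7. We write $\asymp$ for equality up to bounded factors.

The *vertical curves starting with $w$* are the curves $X_{ww'}(\cdot,x)$ and $V_{wq}$. Each has the form $y\mapsto X_w(y,\xi(y))$, where $\xi$ has bounded derivatives. Hence two of them are $O(n_w^kA_w)$-close in $C^k$, including derivatives in the parameters.

Suppose that after $w$ the two curves continue along paths with disjoint vertical strips, taken from a fixed finite list. Then their functions $\xi$ stay a definite distance apart, and
$$|V-\tilde V|\asymp A_w\ \text{ everywhere},\qquad |\partial_y(V-\tilde V)|=O(A_w).\tag{2}$$
For $X_w(\cdot,x)$ and $X_w(\cdot,\tilde x)$ the same holds with $A_w|x-\tilde x|$ in place of $A_w$. In both cases we say that the pair is *regular*, and we write $\mathrm{dist}(V,\tilde V)$ for its $C^1$-distance. Horizontal curves are treated in the same way, with $B_w$.

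## 2. Folded systems and the proof of the Main Theorem

Fix rational numbers $d\in(1/2,1)$, $\gamma>0$ and $\tau>0$. Let $\theta>0$ be small in terms of $r,d,\gamma,\tau$. Its size is determined in §5.

**Definition 2.1.** A *folded system* for $f$ is a graph as above with the following data.

**(F1) Alphabets.** There are a base vertex $o$ and two finite sets $\mathfrak A^-,\mathfrak A^+$ of loops at $o$, called *past* and *future letters*. Letters of the same alphabet have the same length and disjoint strips. For some $\Lambda_\pm>1$,
$$\Lambda_+^{1-\theta}\le\#\mathfrak A^+\le\Lambda_+^{1+\theta},\qquad \Lambda_-^{d-\theta}\le\#\mathfrak A^-\le\Lambda_-^{d+\theta}.$$
A word $w$ with $k$ letters in $\mathfrak A^\pm$ has *size* $s=\Lambda_\pm^{-k}$, and
$$\begin{aligned}
s^{1+\theta}\le|\partial_xX_w|\le s^{1-\theta},\quad &|\partial_yY_w|\le s^{1+\tau}&&\text{for future words},\\
s^{1+\theta}\le|\partial_yY_w|\le s^{1-\theta},\quad &|\partial_xX_w|\ge s^{\gamma}&&\text{for past words}.
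\end{aligned}$$
We require these inequalities strictly for single letters, with a factor $2/(1-\kappa^2)$ to spare. By (1) they then hold for all words. One future letter, denoted $0$, has its horizontal strip between those of two others. Its periodic point is denoted by $P$.

**(F2) Gates.** Two vertices, called *gates*, have squares disjoint from all other squares. For $i=1,2$, a loop $g_i$ at $o$ passes exactly once through gate $i$ and avoids the other gate. The letters avoid the gates. There is a subgraph $\mathcal G_0$ without gates, whose vertices are joined to and from $o$ by paths avoiding the gates.

**(F3) Fold.** In $\mathcal G_0$ there are a path $\pi^-$ ending at a square $Q^-$ and a path $\pi^+$ starting at a square $Q^+$. There are a rectangle $D=J\times J'\subset Q^-$ and an iterate
$$F=(F^1,F^2)=f^m:D\to\mathrm{int}\,Q^+ .$$
The sets $f^i(D)$, $0\le i\le m$, are pairwise disjoint and avoid the gates. One of them, with $i<m$, avoids all the squares.

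Let $H$ be the leaf of any path ending with $\pi^-$, and $V$ the leaf of any path starting with $\pi^+$. We require that $H(J)\subset\mathrm{int}\,J'$ and that $\partial_y(F^1-V\circ F^2)\ne0$ on $D$. We also require that
$$\Phi(x)=(F^1-V\circ F^2)(x,H(x))$$
satisfy $\Phi''>0$ and have a critical point in $\mathrm{int}\,J$. We put $\Theta(H,V)=\min\Phi$.

For a smooth map, $\Theta$ is also defined on curves of long finite paths, since these are $C^2$-close to leaves. If one of its arguments is replaced by the other member of a regular pair, $\Theta$ changes by an amount comparable to their distance. The critical point moves by at most a constant times this distance.

**Definition 2.2.** The map $f$ is *tangent* if $\Theta(H_p,V_q)=0$ for some paths $p,q$ in $\mathcal G_0$, ending with $\pi^-$ and starting with $\pi^+$ respectively. It is *leaky* if $W^u(P)$ meets the basin of a hyperbolic sink.

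Conditions (F1)–(F3) are open in the diffeomorphism and in the charts. Being tangent is a closed condition, and being leaky is an open condition.

**Proposition 2.3.** *Suppose that $f$ has a dissipative folded SRB measure $\mu$, and a related measure $\nu$ with $\delta^s(\nu)>1/2$. Then $f$ has a folded system for which it is tangent and $W^u(P)\subset\mathrm{supp}\,\mu$.*

*Proof.* Choose rational numbers with
$$\tfrac12<d<\delta^s(\nu),\qquad \gamma>\frac{\lambda^u(\nu)}{|\lambda^s(\nu)|},\qquad 0<\tau<\frac{|\lambda^s(\mu)|}{\lambda^u(\mu)}-1 .$$
This fixes $\theta$. Let $K_0$ be the horseshoe with a tangency, and $z$ the tangency point. Let $K_+$ and $K_-$ be Katok horseshoes for $\mu$ and $\nu$, with $\eta$ very small. Join these three horseshoes in both directions by finitely many transverse heteroclinic orbits.

The resulting set contains no curve, whereas $\mathrm{supp}\,\mu$ does. So a periodic orbit of $K_+$ has two distinct transverse homoclinic orbits outside this set. Adding them, we obtain a compact hyperbolic set $K$. Choose one point on each of the two added orbits. These two points are isolated in $K$. The orbit of $z$ is disjoint from $K$, because the invariant manifolds of a point of $K$ are transverse at that point.

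Take a finite $\delta^2$-dense subset of $K$, made of $\delta^2$-dense subsets of each of its pieces and containing the two chosen points. At each point place a square of half-side $\delta$, with axes along $E^u$ and $E^s$, in an adapted metric. Draw an edge when the image of one center is $O(\delta^2)$-close to another. For small $\delta$ the edges are branches, and every orbit of $K$ follows a path. The two chosen points give the gates, and $K_0$ gives $\mathcal G_0$. This proves (F2).

Take $o$ centered in $K_+$. For large $n$, consider $(n,\delta_0)$-separated orbit segments of $K_\pm$, where $\delta_0$ is an expansivity constant and $\delta\ll\delta_0$. Close them into loops at $o$ by paths of bounded length avoiding the gates. Keep a definite fraction which use the same connecting paths. These loops have disjoint strips.

We have $h(\mu)=\lambda^u(\mu)$ and $h(\nu)>d\,|\lambda^s(\nu)|$. So after discarding some loops, (F1) holds with $\Lambda_+$ close to $\exp(n\lambda^u(\mu))$ and $\Lambda_-$ close to $\exp(n|\lambda^s(\nu)|)$.

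A backward iterate of $z$ lies on an unstable leaf of $\mathcal G_0$, and a forward iterate lies on a stable leaf. Take $D$ small around the former, and take $\pi^\pm$ to be long segments of the corresponding paths. Since the tangency is quadratic, (F3) holds, after rotating the chart of $Q^+$ by half a turn if necessary. The map $f$ is tangent.

Finally, $P$ is related to $K_0$, hence to $\mu$. By the inclination lemma, the unstable manifolds of $\mu$-typical orbits accumulate on $W^u(P)$. ∎

Part II proves the following statement.

**Theorem 2.4.** *Let $\mathcal V\subset\mathfrak F$ be open and $I$ a compact interval. Suppose that a given folded system is valid for $f_a$ whenever $f\in\mathcal V$ and $a\in I$. Put*
$$\mathcal B(f)=\{a\in I: f_a\text{ is tangent and not leaky}\}.$$
*For every $\epsilon>0$, the set $\{f:\mathrm{Leb}\,\mathcal B(f)<\epsilon\}$ is open and dense in $\mathcal V$.*

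*Proof of the Main Theorem.* By openness, we may take all charts in a countable dense set and all constants rational. There are then countably many systems. For each one, the open set of pairs $(f,a)$ where it is valid is a countable union of products $\mathcal V\times I$. By Theorem 2.4, for $f$ in a residual set, all the corresponding sets $\mathcal B(f)$ are null.

Let $a$ lie outside these null sets, and suppose that $\mu,\nu$ contradict the theorem. In the system of Proposition 2.3, $f_a$ is tangent, hence leaky. So $\mathrm{supp}\,\mu$ meets the open basin of a sink, and this basin has positive $\mu$-measure. By recurrence and ergodicity, $\mu$ is carried by the sink, which is absurd. ∎

# Part II. Proof of Theorem 2.4

Smooth families are dense in $\mathfrak F$, and all families in §§3–5 are smooth. The *speed* of a pair of curves is $\partial_a\Theta$.

## 3. Slow tangencies

Let $\varphi(z,a)$ be a small function supported in $\mathrm{int}\,D$. By (F3), we can replace $F^1$ by $F^1+\varphi$, modifying $f$ only on an iterate of $D$ which avoids the squares. We call this *adding $\varphi$ to the fold*. It changes no branch, and the size of the perturbation is at most a constant times that of $\varphi$.

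**Proposition 3.1.** *Let $f_{a,h}$ be a smooth family with a folded system, where $a$ ranges over a compact interval. Suppose that for $h=h_0(a)$ the point $P$ has a quadratic homoclinic tangency, depending smoothly on $a$, which $h$ unfolds with non-zero speed. Then there are smooth functions $h_n\to h_0$ in $C^1$ such that $f_{a,h_n(a)}$ is leaky for every $a$.*

The proof is in §8.

**Corollary 3.2.** *Divide $I$ into intervals of length at most $\ell$, all but one of length $\ell$. Suppose that to some of them are attached functions $T(a)$ and $\chi(z)$ such that:*

- *adding $h\chi$ to the fold gives a family as in Proposition 3.1, with $h_0=-T$;*
- *$|T|\le\zeta\ell$, $|T'|\le\zeta$ and $\|\chi\|_{C^r}\le R$.*

*Then a perturbation of size $O(\zeta R/\epsilon)$, supported over these intervals, makes the central proportion $1-\epsilon$ of each full-length one leaky.*

*Proof.* On each such interval add $\psi(a)h_n(a)\chi(z)$ with $n$ large. Here $\psi$ is a cut-off equal to $1$ on the central part, with $|\psi'|=O(1/(\epsilon\ell))$. ∎

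**Proposition 3.3.** *For every $\epsilon>0$, an arbitrarily small perturbation of $f$ has the following property. Outside a set of measure $2\epsilon$, every parameter either lies in a compact set of leaky parameters, or has only tangencies of non-zero speed in $\mathcal G_0$.*

*Proof.* Divide $I$ into intervals of small length $\ell$. Consider one containing a parameter at which $\Theta(H_p,V_q)=\partial_a\Theta(H_p,V_q)=0$. On this interval, $\Theta=O(\ell^2)$ and $\partial_a\Theta=O(\ell)$.

Modify $p$ and $q$ far from the fold so that both are asymptotic to $0^\infty$. The two bounds persist for the new function $T=\Theta$. Apply Corollary 3.2 with $\zeta=O(\ell)$ and a fixed $\chi$ equal to $1$ near all critical points. The other intervals are not affected. ∎

## 4. Gates and rich parameters

Fix a gate and a small $\eta>0$. For $t\in[-3\eta,3\eta]^2$, let $f^t$ be $f$ precomposed with a diffeomorphism equal to
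$$(x,y)\mapsto(x,(1+t_1)y+t_2)$$
on the gate square, and to the identity outside a small neighborhood of it. This changes neither $F$ nor the paths which avoid the gate. In particular it leaves the tangencies of $\mathcal G_0$ unchanged.

### 4.1. Transversality

Fix $a$. Let $W$ be a long path from the gate to $Q^-$, ending with $\pi^-$ and never returning to the gate. Put $\beta=B_W$.

Let $H,\tilde H$ be a regular pair of leaves in the gate square, at distance $\Delta$. Let $V,\tilde V$ be a regular pair of curves starting with $\pi^+$. We assume that these four curves do not depend on $t$, and we allow the members of a pair to coincide. Denote by $\Theta(t)$ the critical value for $V$ and the image of $H$ along $W$. Define $\tilde\Theta(t)$ in the same way.

**Lemma 4.1.** *For all $\sigma>0$ and $z\in\mathbb R$, with $t$ ranging over $[-\eta,\eta]^2$,*
$$\mathrm{Leb}\{|\Theta-z|\le\sigma,\ |\tilde\Theta-z|\le\sigma\}\le\frac{C\sigma^2}{\beta(\beta\Delta+\sigma)},\qquad \mathrm{Leb}\{|\Theta-\tilde\Theta|\le\sigma\}\le\frac{C\sigma}{\beta\Delta+\sigma}.$$
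*Both sets are empty unless $\mathrm{dist}(V,\tilde V)\le C(\beta\Delta+\sigma)$. The constant $C$ does not depend on $W$ or on the curves.*

*Proof.* The images of $H$ and $\tilde H$ in $Q^-$ are $O(\beta\Delta)$-close in $C^1$. This gives the last assertion.

Let $x$ be the critical point, and let $(x_g,y_g)$ be the corresponding point of the gate square after the affine map. Then
$$x_g=X_W(y_g,x),\qquad y_g=(1+t_1)H(x_g)+t_2 .$$
Since $x$ is critical, we may keep it fixed when differentiating $\Theta$. We obtain
$$\nabla_t\Theta=b\cdot(H(x_g),1),\qquad |b|\asymp\beta,$$
and likewise for $\tilde\Theta$. This proves the first bound when $\sigma\ge\beta\Delta$.

Now let $\sigma<\beta\Delta$. We may assume $\mathrm{dist}(V,\tilde V)=O(\beta\Delta)$, so that $|x-\tilde x|=O(\beta\Delta)$ for every $t$. Put $\Delta'=|\tilde H(\tilde x_g)-H(x_g)|$. The equations above give
$$|\tilde x_g-x_g|\le 2\Delta'+O(A_W\beta\Delta).$$
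The leaves have slope at most $1$ and are $\asymp\Delta$ apart. As $W$ is long, it follows that $\Delta'\ge\Delta/C$.

The level curves of $\Theta$ which meet $[-\eta,\eta]^2$ are graphs over the whole interval $|t_1|\le\eta$, within $|t_2|\le3\eta$. Along them,
$$|d\tilde\Theta/dt_1|=|\tilde b|\,\Delta'\ge\beta\Delta/C .$$
Integrating over the levels in $[z-\sigma,z+\sigma]$ gives the first bound.

The second bound is trivial if $\sigma\ge\beta$. Otherwise it follows from the first, by covering the range of $\Theta$, which has length $O(\beta)$, with intervals of length $\sigma$. ∎

### 4.2. Almost every tangency is rich

Let $\mathbb P$ be the uniform Bernoulli measure on pairs $(p,q)$, where $p$ is a left-infinite past word and $q$ a right-infinite future word.

A *context* is a pair of paths avoiding gate 2: a path $w^-$ from $o$ ending with $\pi^-$, and a path $w^+$ starting with $\pi^+$ and ending at $o$. Given a context, write $\Theta_{p,q}(a)=\Theta(H_{pw^-},V_{w^+q})$.

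**Definition 4.2.** A parameter $a$ is *rich* if, for some context, $\partial_a\Theta_{p,q}(a)\neq0$ for all $(p,q)$ and
$$\liminf_{\alpha\to0}\ \alpha^{-1}\,\mathbb P\{|\Theta_{p,q}(a)|\le\alpha\}>0 .$$

**Proposition 4.3.** *Let $E$ be the set of parameters having a tangency of non-zero speed in $\mathcal G_0$. For almost every perturbation $t\in[-\eta,\eta]^2$ of gate 1, almost every $a\in E$ is rich for $f^t$.*

*Proof.* Fix $a_0\in E\cap\mathrm{int}\,I$, with a tangency of speed $v\ne0$. For small $\rho=2^{-j}$, define a context as follows.

- The path $w^-$ consists of $g_1$, a connecting path of bounded length, and a terminal segment of the past of the tangency.
- The path $w^+$ consists of an initial segment of its future and a connecting path of bounded length.

Choose the two segments so that $B_{w^-}\asymp A_{w^+}\asymp\rho$ at $a_0$. By Proposition 1.1, this remains true for $|a-a_0|=O(\rho)$. Constants below do not depend on $\rho$.

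We have $\Theta_{p,q}(a_0)=O(\rho)$, and $\partial_a\Theta_{p,q}$ is close to $v$ near $a_0$. So $\Theta_{p,q}$ has a unique zero near $a_0$, at distance $O(\rho)$. Let $m_t$ be the law of this zero under $\mathbb P$.

Put $N_\alpha(t,a)=\mathbb P\{|\Theta_{p,q}(a)|\le\alpha\}$. We estimate $\int N_\alpha^2\,dt$ by drawing two independent pairs and applying Lemma 4.1, with $\beta\asymp\rho$.

The two past words agree in their last $k$ letters, and no more, with probability at most $\Lambda_-^{-k(d-\theta)}$. In that case $\Delta\ge\Lambda_-^{-k(1+\theta)}/C$. The two stable leaves are within $C(\rho\Delta+\alpha)$ of each other with probability at most $C(\Delta+\alpha/\rho)^{1-2\theta}$. Therefore
$$\int N_\alpha^2\,dt\le C\frac{\alpha^2}{\rho^2}\sum_{k\ge0}\Lambda_-^{-k(d-\theta)+2k\theta(1+\theta)}\le C\frac{\alpha^2}{\rho^2}.$$

Integrate over $|a-a_0|=O(\rho)$, and note that $m_t([a-\alpha,a+\alpha])\le N_{C\alpha}(t,a)$. Letting $\alpha\to0$, we find that for almost every $t$ the measure $m_t$ has a density $\phi_{t,\rho}\in L^2$, with
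$$\int\rho\,\|\phi_{t,\rho}\|_2^2\,dt\le C .$$
By Fatou's lemma, $\liminf_{\rho\to0}\rho\|\phi_{t,\rho}\|_2^2<\infty$ for almost every $t$.

Almost every point of $\{\phi_{t,\rho}>0\}$ is rich. By the Cauchy–Schwarz inequality, this set has measure at least $\|\phi_{t,\rho}\|_2^{-2}$. So for almost every $t$, the rich parameters have positive upper density at $a_0$.

The set $E$ does not depend on $t$. Fubini's theorem and the Lebesgue density theorem conclude the proof. ∎

## 5. Two passages through the fold

**Proposition 5.1.** *For every $\epsilon>0$, there is an arbitrarily small perturbation of $f$ for which all the rich parameters of $f$ are leaky, outside a set of measure $O(\epsilon)$.*

After removing a set of measure $\epsilon$, we may assume that finitely many contexts suffice. We may also assume that for some $c>0$, each remaining rich parameter satisfies, in one of these contexts,
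$$|\partial_a\Theta_{p,q}|\ge c\ \text{ for all }p,q,\qquad \mathbb P\{|\Theta_{p,q}|\le\alpha\}\ge c\alpha\ \text{ for all }\alpha\le c.\tag{3}$$

### 5.1. Scales and the random perturbation

Let $\rho\to0$, and put
$$\alpha=\rho^{2r+2},\qquad e=\alpha^L,\qquad \ell=e^2\alpha^2,\qquad\sigma=e^2\alpha^3,$$
where
$$L=\frac{(\gamma+3)(1+\tau)}{\tau}+\frac{\gamma+2}{2d-1}.$$
This choice, which is possible because $d>1/2$, gives
$$(e\alpha^{-\gamma})^{1+\tau}\le e\alpha^3,\qquad(\sigma/\alpha)^{1-d}\ge e\alpha^{-\gamma-1}.\tag{4}$$

In this section, $A\lesssim B$ and $A=O(B)$ mean $|A|\le C'\rho^{-C\theta}B$. The constant $C$ depends only on $r,d,\gamma,\tau$, and $C'$ does not depend on $\rho$. We write $A\approx B$ when this holds in both directions. We use the notation finitely many times, and we fix $\theta$ so that all the exponents $C\theta$ are less than $\min(1/100,\,d-1/2)$. Sizes of words are rounded to the nearest possible value.

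We make three independent random choices.

1. We perturb gate 2 by $t$, uniform in $[-\eta,\eta]^2$, where $\eta$ is small and fixed.
2. We draw in $Q^-$ a grid of cells of side $\rho^2$, with a uniform random offset. Each cell $\mathfrak c\subset\mathrm{int}\,D$ supports a function $\chi_{\mathfrak c}$, equal to $1$ on a concentric *plateau* of relative area $1-\epsilon/2$, with $\|\chi_{\mathfrak c}\|_{C^r}\le C_\epsilon\rho^{-2r}$.
3. We add $\sum s_{\mathfrak c}\chi_{\mathfrak c}$ to the fold, where the $s_{\mathfrak c}$ are independent and uniform in $[-\alpha\rho^{-1/10},\alpha\rho^{-1/10}]$.

The third perturbation tends to $0$ in $\mathfrak F$ as $\rho\to0$. Below, $F$ denotes the fold before this addition.

A parameter $a_0$ is *successful* if there are a cell $\mathfrak c$ and a function $T$ on $[a_0-\ell,a_0+\ell]\cap I$ satisfying the first condition of Corollary 3.2 with $\chi=\chi_{\mathfrak c}$, and
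$$|T|\lesssim\alpha\ell,\qquad |T'|\lesssim\alpha .$$
We fix $a_0$ satisfying (3), and show that it is successful with high probability.

### 5.2. Candidates

A past word of size $\rho$ has probability $\approx\rho^d$. For each $p$, the set of $q$ with $|\Theta_{p,q}(a_0)|\le\alpha$ has probability $\lesssim\alpha$. By (3), there are $\gtrsim\rho^{-d}$ pairs $(p,q)$ with $|\Theta_{p,q}(a_0)|\le\alpha$ whose pasts end with different words of size $\rho$. We call them *candidates*.

Their critical points in $D$ are $\gtrsim\rho$ apart, so they lie in different cells. We group some of the candidates into $\lfloor\rho^{-1/2}\rfloor$ disjoint couples.

Consider one couple, with members labelled $i=0,1$. Let $z_i\in D$ be the critical point of candidate $i$, with abscissa $x_i^*$, and let $v_i$ be its speed. Let $p_i$ be the suffix of its past of size $\alpha$, and $q_i$ the prefix of its future of size $\alpha$.

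We now let three words vary:

- a past word $p$ of size $\sigma/\alpha$;
- a future word $q$ of size $\sigma/\alpha$;
- a future word $u$, whose length is fixed so that $w=w^+q_0\,u\,p_1w^-$ satisfies $A_w\approx e$.

Let $e_*$ be the size of $q_0u$. By (F1) and (4),
$$e_*\lesssim e\alpha^{-\gamma},\qquad B_w\lesssim e\alpha^3 .$$

Let $H$ be the leaf of $0^\infty p\,g_2\,p_0w^-$, and let $V$ be the leaf of $w^+q_1q\,0^\infty$. They lie in $W^u(P)$ and $W^s(P)$, and only $H$ depends on $t$. We look for an orbit which starts on $H$, crosses the fold near $z_0$, follows $w$, crosses the fold near $z_1$, and lands on $V$. Put
$$\begin{aligned}
E_0(x_0,x_1,a)&=F^1(x_0,H(x_0))-X_w\big(F^2(x_0,H(x_0)),x_1\big),\\
E_1(x_0,x_1,a)&=(F^1-V\circ F^2)\big(x_1,\,Y_w(F^2(x_0,H(x_0)),x_1)\big).
\end{aligned}$$
Suppose that $z_0$ and $z_1$ lie in plateaus, at distance at least $\rho^3$ from their boundaries. Let $s_0,s_1$ be the random translations of their cells. Then the equations of this orbit are $E_i+s_i=0$.

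For $|a-a_0|\le\ell$, Proposition 1.1 gives the following.

- The function $E_i$ is $O(\alpha)$-close in $C^2$ to the function $\Phi(x_i,a)$ of candidate $i$.
- We have $|\partial_{x_1}E_0|\approx e$, and the derivatives of $\partial_{x_1}E_0$ are $O(e)$.
- The function $\partial_{x_0}E_1$ and its derivatives are $O(e\alpha^3)$.

We define a reference point at $a=a_0$. Put $b=\partial_xX_w(F^2(z_0),x_1^*)$, so that $|b|\approx e$. Let $\hat\Phi$ be the function of (F3) for the curves $\hat H_u=Y_w(0,\cdot)$ and $V$. Define $\bar x_1$ by
$$\hat\Phi'(\bar x_1)=-b\,v_1/v_0 .$$
This point, and the curve $V_{u,q}=X_w(\cdot,\bar x_1)$, depend on neither $p$ nor $t$. Let $\bar x_0$ be the critical point of $E_0(\cdot,\bar x_1,a_0)$, and put
$$s_i^*=s_i^*(p,u,q,t)=-E_i(\bar x_0,\bar x_1,a_0).$$
Then $|\bar x_i-x_i^*|\lesssim\alpha$ and $|s_i^*|\lesssim\alpha$. Moreover,
$$s_0^*=-\Theta(H,V_{u,q}),\qquad s_1^*=-\Theta(\hat H_u,V)+O(e\alpha^3).\tag{5}$$

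### 5.3. Cancellation of the speeds

**Lemma 5.2.** *If $|s_i-s_i^*|\le\sigma$ for $i=0,1$ and some $(p,u,q)$, then $a_0$ is successful.*

*Proof.* On the box $|x_i-\bar x_i|\le e\alpha$, $|a-a_0|\le\ell$, we have
$$\partial_{x_1}E_0=-b\,(1+O(\alpha)),\qquad\partial_{x_1}E_1=-\frac{bv_1}{v_0}(1+O(\alpha)),\qquad\partial_aE_i=v_i+O(\alpha).\tag{6}$$
At $x_1=\bar x_1$ we have $E_1+s_1=O(\ell)$. So the equation $E_1+s_1=0$ has a unique solution $x_1=\tilde x_1(x_0,a)$ in the box. Implicit differentiation gives
$$\tilde x_1-\bar x_1=O(e\alpha^2),\qquad\partial_{x_0}\tilde x_1=O(\alpha^3),\qquad\partial^2_{x_0}\tilde x_1=O(\alpha^3+\alpha^6/e).$$

Put $\tilde E(x_0,a)=E_0(x_0,\tilde x_1,a)+s_0$. This is the horizontal distance, just after the first passage, between the image of $H$ and an arc of $W^s(P)$. We have
$$\partial_{x_0}^2\tilde E=\partial_{x_0}^2E_0+o(1),\qquad\partial_{x_0}\tilde E(\bar x_0,a)=O(e\alpha^3).$$
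Hence $\tilde E$ has a non-degenerate critical point within $O(e\alpha^3)$ of $\bar x_0$. Let $T(a)$ be the critical value.

Adding $h$ on the cell of $z_0$ replaces $\tilde E$ by $\tilde E+h$, since the orbit visits this cell only once. So $h=-T(a)$ gives a tangency as in Proposition 3.1.

At $a=a_0$ and at the critical point, $\tilde x_1-\bar x_1=O(\sigma/e)$. Therefore $T(a_0)=O(\sigma)=O(\alpha\ell)$. Finally, by (6),
$$T'=\partial_aE_0-\partial_{x_1}E_0\,\frac{\partial_aE_1}{\partial_{x_1}E_1}=v_0-v_0+O(\alpha).$$
This gives both bounds on $T$. ∎

### 5.4. Measure of the good translations

**Lemma 5.3.** *With probability at least $1-\epsilon$ in $t$, the union of the squares of half-side $\sigma$ centered at the points $s^*(p,u,q,t)$ has area $\gtrsim\alpha^2$.*

*Proof.* The number of triples $(p,u,q)$ is
$$N\approx(\alpha/\sigma)^d\cdot(\alpha/e_*)\cdot(\alpha/\sigma).$$
Put $S=(\sigma/\alpha)^{1-d}\alpha/e_*\approx N\sigma^2/\alpha^2$. By (4), $S\gtrsim1$.

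Say that two triples *collide* if their squares meet. We claim that a given triple $(p,u,q)$ collides on average with $\lesssim S$ triples $(p',u',q')$. Granting this, Markov's inequality bounds the total number of collisions by $O(NS)$, with probability at least $1-\epsilon$. By the Cauchy–Schwarz inequality, the union then has area $\gtrsim\sigma^2N/S\approx\alpha^2$.

*The word $q'$.* Fix $p',u',t$, and compare two words $q'$ whose leaves are at distance $\Delta_1\lesssim\alpha$. At a given point, the functions $E_1$ differ by $\approx\Delta_1$. The reference points differ by $O(\Delta_1)$, which contributes only $O((e+\Delta_1)\Delta_1)$. So the values of $s_1^*$ differ by $\approx\Delta_1$. Distinct words $q'$ give $\Delta_1\gtrsim\sigma$. Hence only $O(1)$ of them can produce a collision.

Now fix only $u'$. By (5), all words $q'$ which produce a collision for some $p'$ and $t$ have leaves within $O(e\alpha^3)$ of each other. So their points $\bar x_1$ are $O(e\alpha^3)$-close, and their curves $V_{u',q'}$ are $O(\sigma)$-close. Choose one of these curves and call it $V_{u'}$. It does not depend on $p'$ or $t$. By (5), a collision implies
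$$|\Theta(H,V_{u,q})-\Theta(H',V_{u'})|\lesssim\sigma,\tag{7}$$
where $H'$ is the leaf associated with $p'$.

*The words $p'$ and $u'$.* Group the words $p'$ according to the length of their common suffix with $p$. In one group the leaves $H,H'$ are at distance $\approx\Delta_0$, with $\sigma\lesssim\Delta_0\lesssim\alpha$. We include $p'=p$ in the group $\Delta_0=\sigma$. A group has $\lesssim(\Delta_0/\sigma)^d$ members.

By Lemma 4.1, the event (7) has probability $\lesssim\sigma/\Delta_0$. It is impossible unless $V_{u'}$ is $O(\Delta_0)$-close to $V_{u,q}$. By (2), this holds for $\lesssim1+\Delta_0/e_*$ words $u'$. The group therefore contributes
$$\lesssim(\sigma/\Delta_0)^{1-d}\,(1+\Delta_0/e_*)\lesssim1+S .$$
The number of groups is at most a constant times $\log(1/\rho)$. This proves the claim. ∎

### 5.5. Proof of Proposition 5.1

Call a couple *good* if its two critical points satisfy the plateau condition of §5.2 and the conclusion of Lemma 5.3 holds. This depends only on $t$ and the grid. Each couple is good with probability at least $1-3\epsilon$. So with probability at least $1-6\epsilon$, at least half of the couples are good.

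Fix such a choice of $t$ and of the grid. For a good couple, the squares of Lemma 5.3 lie within the range of $(s_0,s_1)$. Hence the hypothesis of Lemma 5.2 holds with probability $\gtrsim\rho^{1/5}$.

Different couples use different cells, so these events are independent. There are at least $\frac12\lfloor\rho^{-1/2}\rfloor$ of them. Thus $a_0$ is successful with probability at least $1-7\epsilon$ when $\rho$ is small, uniformly in $a_0$.

Divide $I$ into intervals of length $\ell$. In each interval containing a parameter which satisfies (3), select one such parameter. For some realization of the random perturbation, the intervals whose selected parameter is not successful have total length at most $7\epsilon$.

Apply Corollary 3.2 to the other selected intervals. The new perturbation has size $\lesssim\alpha\rho^{-2r}=\rho^2$. As $\eta$ and $\rho$ are arbitrarily small, Proposition 5.1 follows. ∎

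## 6. End of the proof of Theorem 2.4

The set of pairs $(f,a)$ with $a\in\mathcal B(f)$ is closed in $\mathcal V\times I$. So $\mathrm{Leb}\,\mathcal B(f)$ is upper semicontinuous, which gives openness.

For density, start with a smooth family in $\mathcal V$. Apply in turn Propositions 3.3, 4.3 and 5.1. Take the last two perturbations so small that the compact set of leaky parameters given by Proposition 3.3 stays leaky.

The second perturbation does not change the tangent parameters. After it, almost every tangent parameter is leaky or rich, outside a set of measure $2\epsilon$.

The third perturbation makes the rich parameters leaky, outside a set of measure at most a constant times $\epsilon$. If it is small enough, it adds a set of measure at most $\epsilon$ to the tangent parameters, because being tangent is a closed condition.

The resulting family $g$ has $\mathrm{Leb}\,\mathcal B(g)\le C\epsilon$ with an absolute constant $C$. ∎

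# Part III. Analytic bounds

## 7. Proof of Proposition 1.1

Let $(x_j,y_j)_{0\le j\le n}$ be the orbit along $w$ with prescribed $y_0$ and $x_n$. Writing $(X_j,Y_j)$ for the $j$-th edge, it solves
$$x_{j-1}=X_j(y_{j-1},x_j),\qquad y_j=Y_j(y_{j-1},x_j).$$
This is a fixed point equation for a $\kappa$-contraction in the sup norm. Each component involves only two unknowns, so the derivatives of this contraction are bounded independently of $n$. The implicit function theorem gives item 1, together with the same bounds for all $x_j,y_j$.

In the linearized equations, the derivative of $(x_j,y_j)$ with respect to $x_n$ is at most $\kappa^{n-j}$. Its derivative with respect to $y_0$ is at most $\kappa^j$. This gives item 3.

Let $w_j$ be the initial subpath of length $j$, and put $m_j=\partial_xY_{w_j}(y_0,x_j)$, with $m_0=0$. By (1),
$$\partial_xX_w=\prod_{j=1}^n\frac{\partial_xX_j}{1-m_{j-1}\,\partial_yX_j}.$$
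Each factor is bounded away from zero and has bounded derivatives. This gives the bound $O(n)$ in item 2, and the case of $\partial_yY_w$ is symmetric.

In particular, $\partial_y\partial_xY_{w_j}=O(j\kappa^j)$. So the first derivatives of the logarithm of the $j$-th factor, with respect to $y_0$ and $x_n$, are $O(j\kappa^j+\kappa^{n-j})$. Their sum is bounded, which completes item 2. ∎

## 8. Proof of Proposition 3.1

### 8.1. The return map

Let $H$ and $V$ be the leaves of $0^\infty$ in the base square. The tangency gives an iterate $G=(G^1,G^2)$, smooth in $(a,h)$ and defined near a point of $H$. The function $(G^1-V\circ G^2)(x,H(x))$ has a non-degenerate critical point. Its critical value vanishes at $h=h_0(a)$ and has non-zero derivative in $h$.

Let $(X_n,Y_n)$ represent the word $0^n$. These functions converge to $V(y)$ and $H(x)$ with all derivatives. Put $A=A_{0^n}$ and $B=B_{0^n}$. By (F1), $B/A\to0$.

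The composition $R$ of $G$ with this branch sends $(x,y)$ to $(x^+,y^+)$ when
$$G^1(x,y)-X_n(G^2(x,y),x^+)=0,\qquad y^+=Y_n(G^2(x,y),x^+).\tag{8}$$
We impose three equations on $(x,y,h)$. The first two say that $(x,y)$ is fixed by $R$. The third says that the left side of the first equation in (8), with $x^+$ held fixed, has zero derivative in the direction $(1,\partial_xY_n)$.

As $n\to\infty$ this system converges to the equations of the tangency, which are non-degenerate. So it has a smooth solution $(x_n,y_n,h_n)(a)$, and $h_n\to h_0$ in $C^1$.

Put $y^*=G^2(x_n,y_n)$ and use the coordinates
$$\xi=\pm(x-x_n),\qquad\zeta=\pm(y-Y_n(y^*,x)).$$
For a suitable choice of signs, Proposition 1.1 turns (8) into
$$\Gamma(\xi,\zeta,\xi^+):=c_1\xi^2+c_2\zeta-c_3A\,\xi^+=0,\qquad\zeta^+=-B\,(c_4\xi+c_5\zeta),$$
on a neighborhood of the origin independent of $n$ and $a$. The function $\Gamma$ is decreasing in $\xi^+$. The $c_i$ are functions, and $c_1,c_2$ depend only on $(\xi,\zeta)$. For a uniform constant $C>1$ we have $c_1,c_2,c_3,|c_4|\in[1/C,C]$ and $|c_5|\le C$.

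At the origin, $\det DR=c_2c_4B/(c_3A)$. Since $R$ preserves orientation, $c_4>0$.

### 8.2. The sink

Put $c=1/(4C^2)$ and $\|(\xi,\zeta)\|=\max\big(|\xi|/A,\ |\zeta|/(cA^2)\big)$. For $n$ large and $\|(\xi,\zeta)\|\le c$, the equations above give
$$\|(\xi^+,\zeta^+)\|\le\tfrac12\|(\xi,\zeta)\|.$$
So the origin is a hyperbolic sink, and its basin contains this ball.

### 8.3. The unstable manifold reaches its basin

An *$m$-arc* is an arc of $W^u(P)$ which joins $\{\xi=0\}$ to $\{\xi=m\}$ inside
$$\{0\le\xi\le m,\ -m^2/(2C^2)\le\zeta\le0\}.$$
By the choice of the letter $0$, leaves contained in $W^u(P)$ accumulate on $H$ from both sides. So for a small fixed $m_0\le C^{-4}$, there is an $m_0$-arc for all large $n$.

We claim that if $C^2A<m\le m_0$, the image of an $m$-arc contains an $m/2$-arc on which $|\zeta|\le2CBm$.

At the start of the arc, $\Gamma(\cdot,0)\le0$. At its end,
$$\Gamma(\cdot,m/2)\ge\frac{m^2}{2C}-\frac{CAm}2>0 .$$
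So on some subarc $R$ is defined and $\xi^+$ runs from $0$ to $m/2$. On this subarc $\Gamma(\cdot,0)\ge0$, which gives $|\zeta|\le C^2\xi^2$. It follows that $c_4\xi+c_5\zeta\ge0$, and hence
$$-2CBm\le\zeta^+\le0 .$$
Since $B/A\to0$, we have $2CBm\le(m/2)^2/(2C^2)$ for large $n$. This proves the claim.

Iterate the claim until the first $m\le C^2A$. We obtain a point of $W^u(P)$ with $\xi=0$ and $|\zeta|\le4C^3AB$. For $n$ large, uniformly in $a$, it lies in the ball of §8.2. Thus $f_{a,h_n(a)}$ is leaky. ∎
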